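\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fD}{\mathfrak{D}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dis}{dist}
\DeclareMathOperator{\Hu}{Hull}
\DeclareMathOperator{\Psl}{PSL}
\DeclareMathOperator{\St}{St}

\title{Kleinian groups of Hausdorff dimension at most one half\\ are classical Schottky groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
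\begin{document}
\maketitle
{\let\thefootnote\relax\footnotetext{\emph{keywords:} classical Schottky groups, critical exponent,
carrier graphs.}}

\begin{abstract}
We prove that a finitely generated, torsion-free, non-elementary discrete subgroup of
$\Isom(\HH^N)$ is a classical Schottky group whenever its limit set has Hausdorff dimension at most
$1/2$. The bound depends neither on $N$ nor on the number of generators. It replaces Hou's bound,
which tends to zero with the rank, and also his bound $1/3$ in rank two. For every $N\ge3$ and every
rank $r\ge2$ the constant $1/2$ is best possible: we construct non-classical Schottky groups of
dimension arbitrarily close to $1/2$. The round fundamental domain is obtained by maximizing an
energy over carrier graphs with weighted vertices.
\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Theorem}
Let $N\ge2$ and $d=N-1$. By a Kleinian group we mean a discrete subgroup $\G$ of the full isometry
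group $\Isom(\HH^N)$ of real hyperbolic space. We write $\Lambda_\G\subset\Sp^d$ for its limit set,
$\fD_\G$ for the Hausdorff dimension of $\Lambda_\G$, and $\delta_\G$ for its critical exponent. The
group is \emph{classical Schottky} if it has loxodromic generators $g_1,\dots,g_r$ for which one can
find $2r$ pairwise disjoint closed round balls $B_i^\pm\subset\Sp^d$ with
\begin{equation}\label{pairing}
g_i\bigl(\Sp^d\setminus\inte B_i^-\bigr)=B_i^+\qquad(1\le i\le r).
\end{equation}
For subgroups of $\Psl(2,\mathbb C)$, allowing closed Jordan domains in place of round disks gives
the larger class of \emph{Schottky groups}. Marden \cite{Marden} showed that non-classical Schottky
groups exist, and Yamamoto \cite{Yamamoto} gave explicit ones. Fuchsian Schottky groups are always
classical \cite{Button}.

Phillips and Sarnak \cite{PS}, and Doyle \cite{Doyle} for $N=3$, showed that for $N\ge3$ the limit
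set of a classical Schottky group cannot have dimension close to $d$. The converse problem is to
decide how small the dimension has to be in order to force a group to be classical. Kapovich
(\cite{Kapovich}, Problem 1.6) asked whether a finitely generated Kleinian group with $\delta_\G<1$
is geometrically finite, and whether it is of classical Schottky type. The first question was
answered affirmatively by Liu and Wang \cite{LW}, see also Hou \cite{HouCAT}. On the second, Hou
\cite{Hou2010}, \cite{Hou2020} proved that some positive universal bound suffices in
$\Psl(2,\mathbb C)$. For arbitrary $N$ he recently proved (\cite{HouII}, Theorems 1.1 and 1.2) that
a torsion-free non-elementary Kleinian group with $r$ generators is classical if
\[
\fD_\G\le\lambda_r=\frac1{2000(3r-3)\,[203(6r-1)]^{3r-3}},
\]
and that $\fD_\G\le1/3$ is enough when $r=2$. Here $\lambda_3<10^{-25}$, and $\lambda_r\to0$. In
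this paper we remove the dependence on the rank and find the optimal constant.

\begin{thm}\label{main}
Let $N\ge2$, and let $\G<\Isom(\HH^N)$ be a finitely generated, torsion-free, non-elementary
Kleinian group. If
\[
\fD_\G\le\frac12\qquad\text{or}\qquad\delta_\G\le\frac12,
\]
then $\G$ is classical Schottky.
\end{thm}

The constant cannot be raised, even if parabolic elements are excluded and the rank is fixed.

\begin{thm}\label{sharp}
For every $r\ge2$ and every $s>1/2$ there is a Schottky group $\G<\Psl(2,\mathbb C)$ of rank $r$ with
\[
\frac12<\fD_\G=\delta_\G\le s
\]
which is not classical. Moreover, for each $N\ge3$, its standard extension to $\HH^N$ is not
contained in any classical Schottky subgroup of $\Isom(\HH^N)$.
\end{thm}

Thus for purely loxodromic groups, with ``classical'' understood as in (\ref{pairing}), Kapovich's
second question has a positive answer up to exponent $1/2$ and a negative answer for every larger
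bound.

Theorem \ref{sharp} contradicts Theorem 1.1 of \cite{HouClass}, which asserts that every finitely
generated purely loxodromic Kleinian subgroup of $\Psl(2,\mathbb C)$ with $\fD_\G<1$ is classical.
We use nothing from that paper, and we comment on the discrepancy in Remark \ref{discrepancy}. Our
examples are given by explicit formulas. The proof that they are non-classical and have dimension
less than one is elementary, and it can be read independently of the proof of Theorem \ref{main}.

Since the bound no longer involves the rank, it applies to all subgroups at once. The case of two
generators and bound $1/3$ in the next statement is Corollary 1.3 of \cite{HouII}.

\begin{cor}\label{main-cor}
Let $\G<\Isom(\HH^N)$ be any Kleinian group with $\fD_\G\le1/2$ or $\delta_\G\le1/2$, and let $H<\G$
be finitely generated and non-elementary. Then $H$ has a classical Schottky subgroup of finite index.
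If $H$ is torsion-free, then $H$ itself is classical Schottky.
\end{cor}
\begin{proof}
Neither $\fD_\G$ nor $\delta_\G$ increases on passing to a subgroup. Apply Theorem \ref{main} to $H$,
or to a torsion-free subgroup of finite index given by Selberg's lemma.
\end{proof}

\subsection{Strategy of the proof}
From \cite{HouII} we take the plan of choosing an extremal carrier graph, in the sense of White
\cite{White}, and cutting its edges by perpendicular hyperplanes. There the graph has least total
length, and the rank enters through a separation of the edge lengths into scales. We use a different
extremal problem, whose first-order conditions say exactly that the resulting balls do not overlap.

{\bf Step one:} We reduce to the case where $\G$ is free and convex cocompact. It is then enough to
attach round balls equivariantly to the oriented edges of a tree, so that opposite edges get
complementary balls and the balls at each vertex are disjoint.

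{\bf Step two:} Let $\theta(t)$ be the angular radius of a halfspace seen from signed distance $t$.
We give each vertex $v$ of a carrier graph a weight $w_v\ge0$, cut each edge $e$ leaving $v$ at a
signed distance $t_e$ from $v$, and consider
\[
\sum_vw_v\Bigl(\sum_{e\text{ leaving }v}\theta(t_e)-\pi\Bigr).
\]
The energy of the weighted carrier is the minimum of this sum over the positions of the cuts. We
show that the energy attains a maximum among all weighted carriers with $\max_vw_v=1$.

{\bf Step three:} If $\delta_\G\le1/2$, the maximum is negative. Suitable cuts are read off from the
Poincar\'e series of the branches of the tree, with exponent tending to $1/2$.

{\bf Step four:} At a maximizer we pull two edges off a vertex and attach them to a new vertex,
whose position and weight are free. The energy cannot increase, and this forces the two balls to
have disjoint interiors. Running the argument with all lengths multiplied by a factor $\beta<1$
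removes the tangencies.

{\bf Step five:} For Theorem \ref{sharp} we take a loxodromic element with translation length of
order $k^{-2}$ and rotation angle of order $k^{-1}$. Its orbits of points are $k^{-1}$-separated, up
to a constant, which leaves much room for a second generator. Its nested orbits of round circles,
however, have gaps of order $k^{-2}$ only.

\subsection{Organization of the paper}
Section \ref{s-prelim} contains Step one and the elementary properties of the energy of a single
edge. Sections \ref{s-carrier}, \ref{s-pressure} and \ref{s-classical} carry out Steps two, three and
four, and so prove Theorem \ref{main}. Theorem \ref{sharp} is proved in Section \ref{s-sharp}.

\subsection{Notations}
\begin{itemize}
\item $\dis$ is hyperbolic distance, and $P_\G(s,o)=\sum_{\g\in\G}e^{-s\dis(o,\g o)}$ is the
Poincar\'e series, whose abscissa of convergence is $\delta_\G$. The convex hull of the limit set is
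$\Hu(\Lambda_\G)$. A non-elementary $\G$ is convex cocompact if $\Hu(\Lambda_\G)/\G$ is compact.
\item A graph $X$ has vertex set $V(X)$ and set of unoriented edges $E(X)$. Loops and multiple edges
are allowed. An oriented edge is written $e:v\to v'$, and $\bar e$ is its reverse. The set of
oriented edges starting at $v$ is $\St(v)$, and its cardinality is the valence of $v$.
\item A \emph{free $\G$-tree} is a simplicial tree $T$ on which $\G$ acts freely, with finite
quotient graph $X=T/\G$. If $\G$ has rank $r$, then $|E(X)|-|V(X)|=r-1$.
\item For $t\in[-\infty,\infty]$, the angle of parallelism is $\theta(t)=2\arctan e^{-t}\in[0,\pi]$.
It satisfies
\begin{equation}\label{theta}
\theta(t)+\theta(-t)=\pi,\qquad \theta'(t)=-\frac1{\cosh t}=-\sin\theta(t).
\end{equation}
\item Let $\nu$ be a unit tangent vector at $p\in\HH^N$, let $c$ be the geodesic with $c'(0)=\nu$,
and let $t\in\mathbb R$. The hyperplane perpendicular to $c$ at $c(t)$ bounds a closed halfspace
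containing $c([t,\infty))$, and $B(\nu,t)\subset\Sp^d$ is the ideal boundary of this halfspace. In
the visual sphere at $p$ it is the closed ball with center $\nu$ and angular radius $\theta(t)$.
\end{itemize}

\section{Preliminary Estimates and Structures}\label{s-prelim}
Two outside results are used in the reduction. The first is the theorem of Bishop and Jones
\cite{BJ}, see also \cite{DSU} (Theorem 1.2.1): for a non-elementary Kleinian group, $\delta_\G$ is
the Hausdorff dimension of the conical limit set. In particular $\delta_\G\le\fD_\G$, with equality
for convex cocompact groups. The second is the following.

\begin{thm}[Liu--Wang \cite{LW}, Theorem 1.2; see also Hou \cite{HouCAT}]\label{structural}
A finitely generated torsion-free Kleinian group $\G<\Isom(\HH^N)$ with $\delta_\G<1$ is free and
geometrically finite.
\end{thm}

The exclusion of parabolic elements at exponent exactly $1/2$ is well known. We include the argument.

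\begin{cor}\label{reduction}
Under the hypotheses of Theorem \ref{main}, we have $\delta_\G\le1/2$, and $\G$ is convex cocompact
and free of rank $r\ge2$.
\end{cor}
\begin{proof}
In both cases $\delta_\G\le1/2$, so $\G$ is free and geometrically finite. Its rank is at least two
because it is non-elementary. A geometrically finite group without parabolic elements is convex
cocompact \cite{Bowditch}, so suppose that $a\in\G$ is parabolic. It acts by a Euclidean isometry on
a horosphere through $o$, which gives $\dis(o,a^no)\le2\log n+C$ for $n\ge1$. Choose $b\in\G$ not
commuting with $a$. Since $\G$ is free, $a$ and $b$ generate freely, so the words
$a^{n_1}b\cdots a^{n_j}b$ with all $n_i\ge1$ are distinct. Hence, for $s>1/2$,
\[
\infty>P_\G(s,o)\ge\sum_{j\ge1}Z(s)^j,\qquad Z(s)=e^{-s(C+\dis(o,bo))}\sum_{n\ge1}n^{-2s}.
\]
This is impossible, since $Z(s)\to\infty$ as $s\downarrow1/2$.
\end{proof}

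The next lemma is the nesting argument that ends the proof of Theorem 1.1 in \cite{HouII}.

\begin{lem}\label{nesting}
Let $\G$ be a free convex cocompact Kleinian group of rank $r\ge2$, and let $T$ be a free $\G$-tree.
Suppose that each oriented edge $e$ of $T$ is given a closed round ball $B_e$, such that
\[
B_{\g e}=\g B_e\quad(\g\in\G),\qquad B_{\bar e}=\Sp^d\setminus\inte B_e,
\]
and such that $B_e\cap B_f=\emptyset$ for distinct edges $e,f$ with the same initial vertex. Then
$\G$ is classical Schottky.
\end{lem}
\begin{proof}
If $f$ follows $e$ in a reduced path, then $B_f$ misses $B_{\bar e}$, so $B_f\subset\inte B_e$. By
induction the same holds for the first edge $e$ and last edge $f$ of any reduced path with at least
two edges. Lift a spanning tree of $T/\G$ to a subtree $S\subset T$. If $e,f$ are distinct edges
leaving $S$, there is a reduced path beginning with $\bar e$ and ending with $f$, so
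$B_f\subset\inte B_{\bar e}=\Sp^d\setminus B_e$. The edges leaving $S$ form $r$ pairs $e_i^\pm$ with
$g_i\overline{e_i^-}=e_i^+$, where $g_1,\dots,g_r$ is the free basis of $\G$ determined by $S$. These
elements are loxodromic, and the disjoint balls $B_i^\pm=B_{e_i^\pm}$ satisfy (\ref{pairing}).
\end{proof}

For $x,y,L\ge0$, we define the energy of an edge with length $L$ and end weights $x,y$ by
\begin{equation}\label{W}
W(x,y,L)=\min_{t\in[-\infty,\infty]}\bigl(x\,\theta(t)+y\,\theta(L-t)\bigr).
\end{equation}
The cut $t$ is not required to lie in $[0,L]$. We call the triple $(x,y,L)$ \emph{proper} if
$x<e^Ly$ and $y<e^Lx$. All three entries of a proper triple are positive.

\begin{lem}\label{edge}
The function $W$ has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item It is continuous, symmetric and homogeneous of degree one in $(x,y)$, nondecreasing in $x$ and
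$y$, and nonincreasing in $L$. Moreover $0\le W\le\pi\min\{x,y\}$ and $W\le(x+y)\theta(L/2)$.
\item $W(e^hx,y,L+h)\ge W(x,y,L)$ for $h\ge0$.
\item $W(x,y,L)+W(y,z,L')-\pi y\le W(x,z,L+L')$.
\item If $x\ge e^Ly$, then $W(x,y,L)=\pi y$.
\item If $(x,y,L)$ is proper, the minimum in \textup{(\ref{W})} is attained at exactly one $t$, and
this $t$ is finite. Near such a triple $W$ is smooth, and
\[
\partial_xW=\theta(t),\qquad\partial_yW=\theta(L-t),\qquad
\partial_LW=-x\sin\theta(t)=-y\sin\theta(L-t).
\]
\item For fixed $x>0$, $\sigma\in\mathbb R$ and $\ell\ge0$, as $h\downarrow0$,
\[
W\bigl(x,x(1+\sigma h),\ell h\bigr)-\pi x(1+\sigma h)
=-xh\max_{0\le\phi\le\pi}(\sigma\phi+\ell\sin\phi)+O(h^2).
\]
\end{enumerate}
\end{lem}
\begin{proof}
(a) The first sentence is immediate from (\ref{W}). For the upper bounds take $t=\pm\infty$ and
$t=L/2$.

(b) Since $\cosh(u+h)\le e^h\cosh u$ and $\theta(t)=\int_t^\infty du/\cosh u$, we have
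$e^h\theta(t+h)\ge\theta(t)$. Now replace $t$ by $t+h$ in the definition of the left side.

(c) Let $t$ be a minimizer for $W(x,z,L+L')$. Then
\[
W(x,y,L)\le x\theta(t)+y\theta(L-t),\qquad W(y,z,L')\le y\theta(t-L)+z\theta(L+L'-t).
\]
Add these inequalities and use (\ref{theta}).

(d), (e) The derivative of the expression minimized in (\ref{W}) is
\[
\frac{yq(t)-x}{\cosh t},\qquad q(t)=\frac{\cosh t}{\cosh(L-t)}\le e^L.
\]
If $x\ge e^Ly$, the derivative is nonpositive, so the minimum is the value $\pi y$ at $t=\infty$. If
$L>0$, then $(\log q)'=\tanh t-\tanh(t-L)>0$, and $q$ increases from $e^{-L}$ to $e^L$. So for a
proper triple the unique minimizer is the solution of $q(t)=x/y$, and it depends smoothly on
$(x,y,L)$. The formulas follow by differentiating at this critical point.

(f) By (\ref{theta}), the left side is the minimum over $t$ of
\[
x\theta(t)-x(1+\sigma h)\theta(t-\ell h)=-xh\bigl(\sigma\theta(t)+\ell\sin\theta(t)\bigr)+O(h^2).
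\]
The error is uniform in $t$, since $\theta'$ and $\theta''$ are bounded.
\end{proof}

\section{Weighted Carriers and Their Reductions}\label{s-carrier}
In Sections \ref{s-carrier}--\ref{s-classical}, $\G<\Isom(\HH^N)$ is a free convex cocompact
Kleinian group of rank $r\ge2$.

A \emph{weighted carrier} $\cX=(T,p,w)$ consists of a free $\G$-tree $T$, an equivariant map
$v\mapsto p_v$ from $V(T)$ to $\HH^N$, and an invariant function $v\mapsto w_v$ from $V(T)$ to
$[0,\infty)$. Vertices of valence one and two are allowed. We say that $\cX$ is \emph{normalized} if
$\max_vw_v=1$. The length of an edge $e:v\to v'$ is $L_e=\dis(p_v,p_{v'})\ge0$. Lengths and weights
descend to $X=T/\G$, and by the number of edges of $\cX$ we mean $|E(X)|$.

For $0<\beta\le1$, set
\begin{equation}\label{J}
J_\beta(\cX)=\sum_{e\in E(X)}W(w_v,w_{v'},\beta L_e)-\pi\sum_{v\in V(X)}w_v,
\qquad M_\beta=\sup\{J_\beta(\cX):\cX\text{ normalized}\},
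\end{equation}
where $v,v'$ in the first sum are the ends of $e$. The supremum runs over all free $\G$-trees. An
edge is called \emph{$\beta$-proper} if the triple $(w_v,w_{v'},\beta L_e)$ is proper.

\begin{lem}\label{prune}
For each normalized $\cX$ there is a normalized $\cX'$ with at most $3r-1$ edges and
$J_\beta(\cX')\ge J_\beta(\cX)$.
\end{lem}
\begin{proof}
Fix a vertex $v_0$ of $X$ of weight one. If another vertex has valence one, delete it together with
its edge. By Lemma \ref{edge}(a) this does not decrease $J_\beta$. If another vertex has valence two,
it lies on two distinct edges, because $X$ is not a circle. Erase the vertex and merge these edges.
The length of the new edge is at most the sum of the old lengths, so by Lemma \ref{edge}(a),(c) the
energy again does not decrease. Both operations are performed equivariantly in $T$. When neither
applies, $2|E(X)|\ge3|V(X)|-2$. Since $|V(X)|=|E(X)|-r+1$, this gives $|E(X)|\le3r-1$.
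\end{proof}

\begin{lem}\label{collapse}
If a normalized $\cX$ has an edge that is not $\beta$-proper, then there is a normalized $\cX'$ with
fewer edges and $J_\beta(\cX')\ge J_\beta(\cX)$.
\end{lem}
\begin{proof}
We may assume that the edge is not a loop of $X$. Indeed, loops have positive length, since $\G$ acts
freely on $\HH^N$, so a loop that is not $\beta$-proper is based at a vertex of weight zero. As $X$ is
connected, some edge then joins a vertex of positive weight to one of weight zero, and we use that
edge instead.

Lift the edge to $T$ and orient it as $e:v\to v'$ with $w_v\ge e^{h}w_{v'}$, where $h=\beta L_e$. Its
translates are pairwise disjoint. Collapse each translate $\g e$ to a single vertex with position
$\g p_v$ and weight $w_v$. The result $\cX'$ is a normalized weighted carrier. The terms of (\ref{J})
belonging to $e$ and $v'$ have disappeared, and their sum was zero by Lemma \ref{edge}(d). When an end
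of another edge is moved from $v'$ to $v$, the weight at that end becomes at least $e^hw_{v'}$, and
the third argument of $W$ grows by at most $h$. By Lemma \ref{edge}(a),(b), the term of that edge
does not decrease. If both ends of an edge are moved, apply this twice.
\end{proof}

\begin{prop}\label{maximum}
For each $\beta\in(0,1]$ there is a normalized $\cX$ with $J_\beta(\cX)=M_\beta$ which has at most
$3r-1$ edges, all of them $\beta$-proper.
\end{prop}
We call such a carrier \emph{$\beta$-optimal}. All of its weights and edge lengths are positive.
\begin{proof}
By Lemma \ref{prune} there are normalized carriers $\cX_n$ with at most $3r-1$ edges and
$J_\beta(\cX_n)\to M_\beta$. Projecting the points $p_v$ to $\Hu(\Lambda_\G)$ lengthens no edge, so
we may assume that they lie in the hull. Fix a compact set whose translates cover the hull.

Pass to a subsequence along which the quotient graph is one fixed graph $X$. In the tree of $\cX_n$,
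choose for each $v\in V(X)$ a lift $\tilde v_n$ whose position $p_{v,n}$ lies in the compact set, and
let $w_{v,n}$ be its weight. An edge $e:v\to v'$ of $X$ lifts to an edge from $\tilde v_n$ to
$\g_{e,n}\tilde v'_n$ for some $\g_{e,n}\in\G$, and has length $\dis(p_{v,n},\g_{e,n}p_{v',n})$. After
passing to a further subsequence and renumbering, $p_{v,n}\to p_v$ and $w_{v,n}\to w_v$ for all $v$,
and each sequence $(\g_{e,n})_{n\ge1}$ either is constant or eventually leaves every finite subset
of $\G$.

Define $\cX$ on the tree of $\cX_1$ by giving $\tilde v_1$ the position $p_v$ and the weight $w_v$,
and extending equivariantly. It is normalized. The terms of $J_\beta(\cX_n)$ belonging to vertices,
and to edges with constant $\g_{e,n}$, converge to the corresponding terms of $J_\beta(\cX)$. The
lengths of the other edges tend to infinity by discreteness, so their terms tend to zero by Lemma
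\ref{edge}(a), while their terms in $J_\beta(\cX)$ are nonnegative. Hence $J_\beta(\cX)\ge M_\beta$,
and the supremum is attained. Now apply Lemma \ref{collapse} until every edge is $\beta$-proper.
\end{proof}

\begin{cor}\label{continuity}
For $0<\beta\le1$ we have $M_\beta\le M_1+2(3r-1)(1-\beta)/\beta$.
\end{cor}
\begin{proof}
For real $t$, we have $|\theta(\beta t)-\theta(t)|\le(1-\beta)|t|/\cosh(\beta t)\le(1-\beta)/\beta$,
and the difference vanishes at $t=\pm\infty$. If $t$ is a minimizer for $W(x,y,L)$ and $x,y\le1$,
using the cut $\beta t$ gives
\[
W(x,y,\beta L)\le W(x,y,L)+2(1-\beta)/\beta .
\]
Sum this over the edges of a $\beta$-optimal carrier.
\end{proof}

\section{Dimension, Pressure, and the Sign of the Energy}\label{s-pressure}
This section uses the critical exponent to show that $M_1<0$. The relations (\ref{recursion}) below
are standard in the study of the entropy of metric graphs, compare \cite{Lim}. The inequality in
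(\ref{pressure}) is a version for graphs of the displacement inequalities for free groups in
\cite{ACCS}, \cite{Hou2001} and \cite{BM}. The following lemma converts it into a bound on angles.

\begin{lem}\label{angles}
Let $t_1,\dots,t_n\in[-\infty,\infty]$ satisfy $\sum_i(1+e^{t_i})^{-1}\le1$. Then
$\sum_i\theta(t_i)\le\pi$. The inequality is strict if $n\ge3$ and every $t_i$ is finite.
\end{lem}
\begin{proof}
Set $\mu_i=(1+e^{t_i})^{-1}$. Then $\theta(t_i)=g(\mu_i)$, where
\[
g(\mu)=2\arctan\frac{\mu}{1-\mu},\qquad g'(\mu)=\frac2{\mu^2+(1-\mu)^2},\qquad g(\mu)+g(1-\mu)=\pi .
\]
The function $g$ is increasing, and it is strictly convex on $[0,1/2]$, with $g(0)=0$ and
$g(1/2)=\pi/2$.

If all $\mu_i\le1/2$, convexity gives $g(\mu_i)\le\pi\mu_i$, strictly when $0<\mu_i<1/2$. Both
assertions follow, since among three positive $\mu_i$ at least one is less than $1/2$.

Otherwise we may assume $\mu_1>1/2$. Then $\sum_{i\ge2}\mu_i\le1-\mu_1<1/2$, and convexity gives
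\[
\sum_{i\ge2}g(\mu_i)\le g\Bigl(\sum_{i\ge2}\mu_i\Bigr)\le g(1-\mu_1)=\pi-g(\mu_1).
\]
The first inequality is strict when at least two of its summands are positive.
\end{proof}

\begin{prop}\label{negative}
If $\delta_\G\le1/2$, then $M_1<0$.
\end{prop}
\begin{proof}
Let $\cX=(T,p,w)$ be $1$-optimal, and let $d_T$ be the path metric on $T$ with edge lengths $L_e$.
For $s>1/2$ and $v\in V(T)$, set
\[
P_v=\sum_{u\in V(T)}e^{-s\,d_T(v,u)}.
\]
This series converges, because $d_T(v,u)\ge\dis(p_v,p_u)$, the set $V(T)$ is a finite union of free
orbits, and $s>\delta_\G$. For $e:v\to v'$, let $P_e$ be the part of $P_v$ coming from those $u$ for
which the path from $v$ to $u$ starts with $e$. Then
\begin{equation}\label{recursion}
P_v=1+\sum_{e\in\St(v)}P_e,\qquad P_e=e^{-sL_e}(P_{v'}-P_{\bar e}).
\end{equation}
Define the $\G$-invariant real numbers $\tau_e(s)=\log\bigl((P_v-P_e)/P_e\bigr)$. By
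(\ref{recursion}), applied to $e$ and to $\bar e$,
\begin{equation}\label{pressure}
\tau_e(s)+\tau_{\bar e}(s)=2sL_e,\qquad
\sum_{e\in\St(v)}\frac1{1+e^{\tau_e(s)}}=\frac{P_v-1}{P_v}<1 .
\end{equation}
There are finitely many orbits of edges, so along some sequence $s\downarrow1/2$ every $\tau_e(s)$
has a limit $\tau_e\in[-\infty,\infty]$. These limits satisfy
\[
\tau_{\bar e}=L_e-\tau_e,\qquad\sum_{e\in\St(v)}\frac1{1+e^{\tau_e}}\le1 .
\]
Use $\tau_e$ as the cut in (\ref{W}), collect terms by vertices, and apply Lemma \ref{angles}:
\begin{equation}\label{two}
M_1=J_1(\cX)\le\sum_{v\in V(X)}w_v\Bigl(\sum_{e\in\St(v)}\theta(\tau_e)-\pi\Bigr)\le0 .
\end{equation}
If some $\tau_e$ is infinite, the first inequality in (\ref{two}) is strict by Lemma \ref{edge}(e),
since $e$ is $1$-proper. If all $\tau_e$ are finite, the second is strict by Lemma \ref{angles},
since all weights are positive and $r\ge2$ forces a vertex of valence at least three.
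\end{proof}

\section{Classical in Arbitrary Rank}\label{s-classical}
Let $\cX=(T,p,w)$ be $\beta$-optimal. For an oriented edge $e:v\to v'$ of $T$, let $\nu_e$ be the unit
tangent vector at $p_v$ pointing to $p_{v'}$, and let $t_e\in\mathbb R$ be the minimizer for
$W(w_v,w_{v'},\beta L_e)$. By its uniqueness,
\begin{equation}\label{cuts}
t_{\g e}=t_e,\qquad t_e+t_{\bar e}=\beta L_e .
\end{equation}
The variation in the next proof is a weighted form of the vertex splitting familiar from Steiner
trees and minimal carrier graphs \cite{White}. It leads to a comparison of
$|\sum\sin\theta_i\,\nu_i|$ with $\sin\sum\theta_i$. The same comparison is used by Jiang and
Polyanskii \cite{JP} to merge spherical caps in their proof of the zone conjecture.

\begin{prop}\label{split}
Suppose that $M_\beta\le0$ and that $\cX$ is $\beta$-optimal. Then any two distinct edges $e_1,e_2$
of $T$ with the same initial vertex $v$ satisfy
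\[
\angle(\nu_{e_1},\nu_{e_2})\ge\theta(t_{e_1})+\theta(t_{e_2}).
\]
\end{prop}
\begin{proof}
Write $\nu_i=\nu_{e_i}$ and $\theta_i=\theta(t_{e_i})\in(0,\pi)$, and set
\[
\alpha=\theta_1+\theta_2,\qquad\psi=\angle(\nu_1,\nu_2),\qquad
z=\sin\theta_1\,\nu_1+\sin\theta_2\,\nu_2 .
\]
We build a new tree $T^*$ as follows. For each $\g\in\G$, add a vertex $\g v^*$, join it to $\g v$ by
a new edge, and move the initial ends of $\g e_1$ and $\g e_2$ from $\g v$ to $\g v^*$. Collapsing the
new edges gives back $T$, so $T^*$ is a free $\G$-tree. Fix $\sigma\in\mathbb R$ and a tangent vector
$u$ at $p_v$. For small $h>0$, let $\cX_h$ be the weighted carrier on $T^*$ in which the old vertices
keep their positions and weights, and
\[
p_{v^*}=\exp_{p_v}(hu/\beta),\qquad w_{v^*}=w_v(1+\sigma h).
\]
Its largest weight $m$ is at least one. Since $J_\beta$ is homogeneous in the weights and
$M_\beta\le0$,
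\begin{equation}\label{compare}
J_\beta(\cX_h)\le mM_\beta\le M_\beta=J_\beta(\cX).
\end{equation}

We compute $J_\beta(\cX_h)$ to first order. Moving the initial end of $e_i$ changes the weight at
that end by $w_v\sigma h$, and changes $\beta L_{e_i}$ by $-h\langle u,\nu_i\rangle+O(h^2)$. By Lemma
\ref{edge}(e), the term of this edge changes by
\[
w_vh\bigl(\sigma\theta_i+\sin\theta_i\,\langle u,\nu_i\rangle\bigr)+O(h^2).
\]
If $e_2$ is a translate of $\bar e_1$, then the two moved ends belong to one edge of $X$. By the chain
rule, the term of that edge changes by the sum of the same two expressions. The new edge has length
$h|u|/\beta$, so the joint contribution of the new edge and the new vertex is given by Lemma
\ref{edge}(f) with $x=w_v$ and $\ell=|u|$. Altogether,
\[
J_\beta(\cX_h)-J_\beta(\cX)
=w_vh\Bigl(\sigma\alpha+\langle u,z\rangle-\max_{0\le\phi\le\pi}(\sigma\phi+|u|\sin\phi)\Bigr)+O(h^2).
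\]
Since $w_v>0$, it follows from (\ref{compare}) that
\begin{equation}\label{first-order}
\sigma\alpha+\langle u,z\rangle\le\max_{0\le\phi\le\pi}(\sigma\phi+|u|\sin\phi)
\qquad\text{for all }\sigma\text{ and }u .
\end{equation}

Taking $u=0$ and $\sigma=1$ gives $\alpha\le\pi$. Next take a unit vector $u$ with
$\langle u,z\rangle=|z|$, and take $\sigma=-\cos\alpha$. The function $\sigma\phi+\sin\phi$ is concave
on $[0,\pi]$ and its derivative vanishes at $\phi=\alpha$. So (\ref{first-order}) becomes
$|z|\le\sin\alpha$. Finally,
\[
\begin{aligned}
|z|^2&=\sin^2\theta_1+\sin^2\theta_2+2\sin\theta_1\sin\theta_2\cos\psi,\\
\sin^2\alpha&=\sin^2\theta_1+\sin^2\theta_2+2\sin\theta_1\sin\theta_2\cos\alpha .
\end{aligned}
\]
Hence $\cos\psi\le\cos\alpha$. Both angles lie in $[0,\pi]$, so $\psi\ge\alpha$.
\end{proof}

\begin{thm}\label{criterion}
Let $\G<\Isom(\HH^N)$ be a free convex cocompact Kleinian group of rank $r\ge2$. If $M_1<0$, then
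$\G$ is classical Schottky.
\end{thm}
\begin{proof}
By Corollary \ref{continuity} there is $\beta\in(0,1)$ with $M_\beta<0$. Let $\cX=(T,p,w)$ be
$\beta$-optimal. For each oriented edge $e$ of $T$, set
\[
t_e'=t_e+\tfrac12(1-\beta)L_e,\qquad B_e=B(\nu_e,t_e').
\]
By (\ref{cuts}), $B_{\g e}=\g B_e$ and $t'_e+t'_{\bar e}=L_e$. The second identity says that $B_e$ and
$B_{\bar e}$ come from the two sides of one hyperplane, so $B_{\bar e}=\Sp^d\setminus\inte B_e$.

Let $e,f\in\St(v)$ be distinct. Seen from $p_v$, the balls $B_e,B_f$ have centers $\nu_e,\nu_f$ and
angular radii $\theta(t'_e),\theta(t'_f)$. All edge lengths are positive and $\theta$ is strictly
decreasing, so Proposition \ref{split} gives
\[
\theta(t'_e)+\theta(t'_f)<\theta(t_e)+\theta(t_f)\le\angle(\nu_e,\nu_f).
\]
Therefore the closed balls $B_e$ and $B_f$ are disjoint, and Lemma \ref{nesting} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
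By Corollary \ref{reduction}, $\G$ is convex cocompact and free of rank at least two, with
$\delta_\G\le1/2$. Proposition \ref{negative} gives $M_1<0$, so $\G$ is classical by Theorem
\ref{criterion}.
\end{proof}

\begin{rem}
The rank affects the choice of $\beta$, and hence the size of the gaps between the balls, but it does
not affect the threshold. Theorem \ref{structural} enters only through Corollary \ref{reduction}, and
is not needed for a group already known to be free and convex cocompact.
\end{rem}

\section{Non-Classical Groups of Dimension Close to One Half}\label{s-sharp}
We now prove Theorem \ref{sharp}. Identify $\Sp^2$ with $\mathbb C\cup\{\infty\}$. For an integer
$k>160$, set
\[
\omega=\exp\Bigl(\frac1{k^2}+\frac{2\pi i}k\Bigr),\qquad\rho=\frac{20}{k^2},\qquad
\iota(z)=1+\frac{\rho^2}{z-1},
\]
and define
\[
a(z)=\omega^2z,\qquad b(z)=\omega\,\iota(z),\qquad\G_k=\langle a,b\rangle<\Psl(2,\mathbb C).
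\]
Note that $\rho<1/(8k)<10^{-3}$. For $n\in\mathbb Z$ let $D_n=\{z:|z-\omega^n|\le\rho|\omega|^n\}$,
so that $D_n=\omega^nD_0$. The map $\iota$ is an involution which exchanges the interior and exterior
of $D_0$, and $b^{-1}ab=\iota a\iota$.

\begin{lem}\label{spacing}
Set $\Delta_n=|\omega^n-1|/|\omega|^{n/2}$. For $n\ne0$ we have
\begin{equation}\label{separation}
|\omega^n-1|\ge\frac{\max\{1,|\omega|^n\}}{4k}>2\rho\max\{1,|\omega|^n\}.
\end{equation}
For $1/2<s<1$ there is a constant $C_s$, independent of $k$, with
$\sum_{n\ne0}\Delta_n^{-2s}\le C_sk^2$.
\end{lem}
\begin{proof}
We have $\Delta_n^2=4\sinh^2\bigl(n/(2k^2)\bigr)+4\sin^2(\pi n/k)$. Write $n=j+kl$ with integers $j,l$
and $-k/2<j\le k/2$. Then $|n|\ge k|l|/2$ and $|\sin(\pi n/k)|\ge2|j|/k$, so
\[
\Delta_n\ge\max\Bigl\{2\sinh\frac{|l|}{4k},\ \frac{4|j|}k\Bigr\}\ge\frac{\max\{|j|,|l|\}}{2k}.
\]
In particular $\Delta_n\ge1/(2k)$ for $n\ne0$. This gives $|\omega^n-1|\ge1/(4k)$ when
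$|\omega|^n\ge1/4$, and the same bound is trivial when $|\omega|^n<1/4$. Applying it to $n$ and to
$-n$ proves (\ref{separation}).

For $m\ge1$ there are at most $8m$ pairs $(j,l)$ with $\max\{|j|,|l|\}=m$. Separating the terms with
$|l|\le k$ from the others, and comparing each sum with an integral, we get
\[
\begin{aligned}
\sum_{n\ne0}\Delta_n^{-2s}
&\le\sum_{m=1}^k8m\Bigl(\frac{2k}m\Bigr)^{2s}+2k\sum_{l>k}\Bigl(2\sinh\frac l{4k}\Bigr)^{-2s}\\
&\le k^2\left(\frac{8\cdot4^s}{2-2s}+2\int_1^\infty\Bigl(2\sinh\frac x4\Bigr)^{-2s}dx\right).
\end{aligned}
\]
The integral converges, which completes the proof.
\end{proof}

\begin{prop}\label{dimension}
The group $\G_k$ is a Schottky group freely generated by $a,b$. For each $s\in(1/2,1)$, we have
$\delta_{\G_k}\le s$ for all sufficiently large $k$.
\end{prop}
\begin{proof}
By (\ref{separation}) the disks $D_n$ are pairwise disjoint, so they project to two disjoint embedded
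closed disks in the torus $\mathbb C^*/\langle a\rangle$. The unit circle projects to a simple closed
curve, which can be isotoped off these two disks. A lift $\Sigma$ of the resulting curve is a Jordan
curve which separates $0$ from $\infty$ and misses $a\Sigma$ and every $D_n$. The open annulus between
$\Sigma$ and $a\Sigma$ contains one disk $a^mD_0$ and one disk $a^nD_1$. The element $a^nba^{-m}$ maps
the exterior of the first onto the interior of the second. Thus $a$ and $a^nba^{-m}$ pair four
disjoint closed Jordan domains, which proves the first assertion.

For a M\"obius map $g$, let $\|g'(z)\|=|zg'(z)/g(z)|$ be its derivative in the metric $|dz|/|z|$.
Multiplication by $\omega$ is an isometry of this metric. If $z\in D_n$ and $n\ne0$, then
$\iota(z)\in D_0$, and $|z-1|\ge|\omega^n-1|/2$ by (\ref{separation}). Hence
\[
\|\iota'(z)\|=\frac{|z|}{|\iota(z)|}\cdot\frac{\rho^2}{|z-1|^2}
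\le\frac{(1+\rho)|\omega|^n}{1-\rho}\cdot\frac{4\rho^2}{|\omega^n-1|^2}\le\frac{8\rho^2}{\Delta_n^2}.
\]
By Lemma \ref{spacing},
\[
Q:=\sum_{n\ne0}\Bigl(\frac{8\rho^2}{\Delta_n^2}\Bigr)^s\le3200^sC_s\,k^{2-4s}.
\]
Since $s>1/2$, we have $Q<1$ for large $k$.

Every element of $\G_k$ is a word in $\omega$ and $\iota$, so it can be written as $\omega^ng$ with
$n\in\mathbb Z$ and
\[
g=\iota\omega^{n_1}\cdots\iota\omega^{n_m}\iota^{\varepsilon},\qquad
m\ge0,\quad n_1,\dots,n_m\ne0,\quad\varepsilon\in\{0,1\}.
\]
The point $z_0=1+\rho\in D_0$ is fixed by $\iota$, and $\iota'(z_0)=-1$. So $g(z_0)\in D_0$ for every
such word $g$, and the chain rule gives $\sum_g\|g'(z_0)\|^s\le2\sum_{m\ge0}Q^m$. The spherical metric
is $\kappa(z)|dz|/|z|$, where $\kappa(z)=2|z|/(1+|z|^2)$, and $\kappa\le4e^{-|n|/k^2}$ on $D_n$. If
$o$ is the center of the ball model, the spherical derivative of an isometry $\g$ is at least
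$e^{-\dis(o,\g o)}$ at every point of $\Sp^2$. Evaluating at $z_0$, we obtain
\[
P_{\G_k}(s,o)\le\frac2{1-Q}\sum_{n\in\mathbb Z}\Bigl(\frac{4e^{-|n|/k^2}}{\kappa(z_0)}\Bigr)^s<\infty .
\]
Hence $\delta_{\G_k}\le s$.
\end{proof}

The next lemma shows that a nested $a$-orbit of round circles has gaps much smaller than $\rho$.

\begin{lem}\label{circles}
Let $C$ be a round circle which separates $0$ from $\infty$ and is disjoint from $aC$, and let
$|z-1|\le4\rho$. Then for some $n\in\mathbb Z$ the circle $a^nC$ has radius greater than $1/2$,
surrounds $z$, and lies at a Euclidean distance between $\rho/4$ and $\rho/2$ from $z$.
\end{lem}
\begin{proof}
The circle $a^nC$ has center $c_n=\omega^{2n}c_0$ and radius $R_n=e^{2n/k^2}R_0$. Consecutive circles
are disjoint and both surround $0$, so they are nested. Thus
\begin{equation}\label{nested}
|\omega^2-1|\,|c_n|=|c_{n+1}-c_n|<R_{n+1}-R_n\le\frac{2.1}{k^2}R_n .
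\end{equation}
With (\ref{separation}) this gives $|c_n|\le8.4R_n/k<0.06R_n$.

Set $f_n=R_n-|z-c_n|$. Then $f_n\to-|z|<0$ as $n\to-\infty$, and $f_n\ge0.94R_n-|z|\to\infty$ as
$n\to\infty$. Let $n$ be the least integer with $f_n\ge\rho/4$. From $0.94R_{n-1}<|z|+\rho/4$ we get
$R_{n-1}<1.1$. So by (\ref{nested}),
\[
f_n-f_{n-1}<2(R_n-R_{n-1})<\frac5{k^2}=\frac\rho4 .
\]
Hence $\rho/4\le f_n<\rho/2$. As $f_n>0$, the circle $a^nC$ surrounds $z$ at distance $f_n$, and
$1.06R_n>|z|$ gives $R_n>1/2$.
\end{proof}

\begin{prop}\label{nonclassical}
Let $k>160$ and $N\ge3$. No classical Schottky subgroup of $\Isom(\HH^N)$ contains the standard
extensions of both $a$ and $b^{-1}ab=\iota a\iota$.
\end{prop}
\begin{proof}
Suppose that $H$ is such a group. Let $\mathcal S$ be the family of $H$-translates of the spheres
$\partial B_i^\pm$ in (\ref{pairing}). Any two members of $\mathcal S$ are equal or disjoint.
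Moreover, for each $g\ne1$ in $H$, some member of $\mathcal S$ separates the two fixed points of $g$
and is disjoint from its image under $g$. To see this, conjugate $g$ to a cyclically reduced word, and
let $B=B_i^\pm$ if the first letter of the word is $g_i^{\pm1}$. Then $gB\subset\inte B$ by
(\ref{pairing}), so $\partial B$ has both properties.

A round sphere which separates two points of $\Sp^2\subset\Sp^d$ meets $\Sp^2$ in a round circle.
Applying the previous paragraph to $a$ and to $\iota a\iota$, we therefore get circles $C$ and
$\iota C'$ in $\Sp^2$, where both $C$ and $C'$ satisfy the hypothesis of Lemma \ref{circles}. Since
$\mathcal S$ is invariant under $a$ and $\iota a\iota$,
\begin{equation}\label{dichotomy}
a^mC\text{ and }\iota a^nC'\text{ are equal or disjoint, for all }m,n\in\mathbb Z .
\end{equation}

Apply Lemma \ref{circles} to $C'$ and $z=1$, and set $K=\iota a^nC'$ for the resulting $n$. The map
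$\iota$ exchanges $1$ and $\infty$, and $|\iota(z)-1|=\rho^2/|z-1|$. So $K$ is a Euclidean circle
surrounding $1$, whose farthest point from $1$ is at a distance between $2\rho$ and $4\rho$. Its
center $z^*$ and radius $R^*$ therefore satisfy
\[
|z^*-1|\le4\rho,\qquad\rho\le R^*\le4\rho .
\]
Now apply Lemma \ref{circles} to $C$ and $z^*$. We obtain a circle $a^mC$ passing within $\rho/2$ of
$z^*$, so it has a point strictly inside $K$. Its radius exceeds $1/2$, so it also has a point
strictly outside $K$. Hence $a^mC$ meets $K$ and is different from $K$, contrary to
(\ref{dichotomy}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We may assume $s<1$. By Proposition \ref{dimension}, choose $k>160$ with $\delta_{\G_k}\le s$. Let
$\G$ be the kernel of the homomorphism $\G_k\to\mathbb Z/(r-1)\mathbb Z$ with $a\mapsto0$ and
$b\mapsto1$. It has index $r-1$, so it is free of rank $r$ and convex cocompact. It is a Schottky
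group, because by \cite{Maskit} this holds for every finitely generated, free, purely loxodromic
subgroup of $\Psl(2,\mathbb C)$ with nonempty region of discontinuity. By convex cocompactness,
$\fD_\G=\delta_\G\le s$. Since $\G$ contains $a$ and $b^{-1}ab$, Proposition \ref{nonclassical} shows
that it lies in no classical Schottky group, in any dimension $N\ge3$. Finally, $\delta_\G>1/2$ by
Theorem \ref{main}.
\end{proof}

\begin{rem}\label{discrepancy}
The argument of \cite{HouClass} assumes that the infimum of the dimensions of non-classical Schottky
groups is less than one. It then seeks a contradiction from a non-classical Schottky group whose
dimension equals this infimum, and the existence of such a group is asserted at the end of Section 2
of the arXiv version. By Theorems \ref{main} and \ref{sharp}, the infimum is $1/2$ and it is not
attained. The groups $\G_k$ leave every compact subset of Schottky space, since the translation
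length $2/k^2$ of $a$ tends to zero.
\end{rem}

\end{document}
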